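\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\vv}{^{\mathsf v}}
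\newcommand{\Diff}{\mathrm{Diff}_\partial}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Ann}{Ann}

\title[Exotic smooth structures in fixed fiber dimension]{Exotic smooth structures on bundles\\ of fixed fiber dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goette, Igusa and Williams classified the exotic smooth structures on a manifold bundle $M\to B$ by a homology class in $M$. Their classification is rational, and it holds after the fibers are multiplied by a disk of large dimension. We show that one interval is enough to realize these structures. If the fibers have dimension at least $4$, then all smooth structure classes in a subgroup of finite index occur on $M\times I$, whatever the dimension of $B$. The bound $4$ is optimal.

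The first step is to construct, for all odd $d\ge5$ and all $k\ge1$, a smooth $D^d$-bundle over $S^{4k}$ with nonzero higher torsion. Thus the Farrell-Hsiang classes exist in all degrees for each of these disks.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and outline}

Building on the work of Dwyer, Weiss and Williams \cite{DWW}, Goette, Igusa and Williams \cite{GIW} computed rationally the group of stable exotic smooth structures on a smooth bundle $M\to B$. Here ``stable'' means that the fibers may be multiplied by a disk of arbitrarily large dimension. The computation does not say in which dimension a given structure first appears.

The known answers require the fiber dimension $n$ to grow with the base dimension $q$. Goette and Igusa \cite{GI} realized a rational spanning set on $M\times I$ when $n$ is odd and $n\ge 2q+3$. Arguments which use concordance stability \cite{I:Stab} have a similar limitation, since Krannich and Randal-Williams \cite{KRW} proved that the rational stable range of $D^n$ is exactly $n-4$ for $n\ge10$. The basic examples are the $D^d$-bundles over $S^{4k}$ found by Farrell and Hsiang \cite{FH} for $d$ odd and large compared to $k$. The best range we know of for these is $4k$ up to about $3d/2$, also from \cite{KRW}.

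In this paper we remove the dependence on the base and find the smallest fiber dimension for which this can be done.

\subsection{Main results}

Let $p:M\to B$ be a smooth bundle whose fiber $X$, base $B$ and total space $M$ are compact and oriented. Put $n=\dim X$ and $q=\dim B$, and suppose that $\partial B=\partial_0B\cup\partial_1B$. We write $\partial\vv M$ and $T\vv M$ for the vertical boundary and vertical tangent bundle, and $M_A$ for $p^{-1}(A)$. The main theorem of \cite{GIW}, Theorem 2.2.3, says that the \emph{smooth structure class} is an isomorphism
\[
\Theta:\pi_0\widetilde\cS^s_{B,\partial_0B}(M)\otimes\RR\cong\bigoplus_{k>0}H_{q-4k}(M,M_{\partial_1B};\RR),
\]
where $\widetilde\cS^s_{B,\partial_0B}(M)$ is the space of stable tangential smoothings of $M$ which are standard over $\partial_0B$. The group of components of this space is finitely generated. So its image under $\Theta$ is a lattice, which we call $\Lambda_M$.

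By a \emph{topologically trivial $h$-cobordism} on $M$ we mean a smooth bundle $W\to B$ with a fiberwise homeomorphism $M\times I\to W$ which is a diffeomorphism near $M\times0\cup(\partial\vv M\cup M_{\partial_0B})\times I$. Such a $W$ is a tangential smoothing of $M\times I$, so it has a class $\Theta(W)\in\Lambda_M$.

\begin{mainthm}\label{thmA}
Suppose that $n\ge4$, and let $B$ have any dimension. Then there is an integer $m\ge1$ so that every element of $m\Lambda_M$ is the smooth structure class of a topologically trivial $h$-cobordism on $M$.

For $n\le3$ this fails for each of the bundles $S^{4k}\times D^n\to S^{4k}$, $k\ge1$.
\end{mainthm}

In particular, for any bundle at all, a subgroup of finite index in $\Lambda_M$ is realized on $M\times D^5$. The factor $I$ in Theorem \ref{thmA} cannot be omitted. As Randal-Williams observed (see \cite{Jain}), bundles with closed fibers of dimension $n\ne4$ have no exotic tangential smoothings. The theorem is an existence statement. We do not claim that $\Theta$ remains a complete invariant unstably, and we do not estimate $m$.

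The proof starts with the case of disks. Let $\Diff(Y)$ be the group of diffeomorphisms of $Y$ which are the identity near $\partial Y$.

\begin{mainthm}\label{thmB}
For every odd $d\ge5$ and every $k\ge1$ there is an element of $\pi_{4k-1}\Diff(D^d)$ whose associated bundle over $S^{4k}$ has nonzero higher Igusa-Klein torsion.
\end{mainthm}

\begin{maincor}\label{corC}
Let $C(D^n)$ be the smooth concordance group of $D^n$ and $\cH(\ast)$ the stable $h$-cobordism space of a point. The stabilization map $BC(D^n)\to\cH(\ast)$ is onto on all rational homotopy groups if $n\ge4$, and is zero on all of them if $n\le3$.
\end{maincor}

Theorem \ref{thmB} agrees with the conjectural picture in \cite{RW}. The closest earlier results in unbounded degrees concern topological Pontryagin classes instead of higher torsion. Galatius and Randal-Williams \cite{GRW} showed that these are algebraically independent on $BTop(d)$ for $d\ge4$. Krannich and Kupers \cite{KK3} showed, using embedding calculus and rational homotopy theory, that they are detected on spheres for $d\ge6$.

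\subsection{Outline of paper}

There are three sections.

Section \ref{sec1} proves Theorem \ref{thmB}. After a review of higher torsion (\ref{ss11}), it has two steps.

(\ref{ss12}) \emph{Circle bundles in Euclidean space.} For every $r$, some circle bundle over $\CP^r$ with nonzero Euler class embeds fiberwise in $\RR^5$.

(\ref{ss13}) \emph{Surgery along a circle bundle.} We replace a tube around these circles in $D^d$ by a mapping torus with monodromy of order $6$. This is a fiberwise form of the knot surgery of \cite{FS}, and the interplay of the primes $2$ and $3$ is familiar from the examples of Conner and Floyd \cite{CF}. The result inherits the torsion of the circle bundle.

Section \ref{sec2} produces similar disk bundles with a prescribed vertical tangent bundle. After a review of embedding calculus (\ref{ss21}), it also has two steps.

(\ref{ss22}) \emph{Localization.} The Euler class vanishes on the tube. By inverting it, as in the Borel localization theorem, we show that our examples die in any given stage of the Taylor tower.

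(\ref{ss23}) \emph{Changing the tangent bundle.} A theorem of Krannich and Kupers \cite{KK1} allows such examples to be moved between simply connected spin manifolds. We apply it in families.

Section \ref{sec3} proves Theorem \ref{thmA}. As in the immersed Hatcher construction of \cite{GI}, we insert the disk bundles into $M$ along stratified embeddings. We get these embeddings from the Pontryagin-Thom construction and an $h$-principle, which puts no bound on $q$.

Corners are rounded without comment.

\section{Disk bundles of fixed dimension}\label{sec1}

\subsection{Review of higher torsion}\label{ss11}

Let $\tau=\sum_{k>0}\tau_{2k}$, with $\tau_{2k}(E)\in H^{4k}(B;\RR)$, be the Igusa-Klein torsion of a smooth bundle $E\to B$. We use it only when the fibers are compact and oriented and $\pi_1B$ acts trivially on their homology. We need the following properties, from \cite{I:Book} and \cite{I:Ax}.
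\begin{enumerate}
\item[(T1)] $\tau$ is natural. In particular it is zero on trivial bundles.
\item[(T2)] $\tau(E_1\cup E_2)=\tau(E_1)+\tau(E_2)-\tau(E_1\cap E_2)$ when $E_1,E_2$ are glued along a codimension $0$ subbundle of their vertical boundaries.
\item[(T3)] An oriented linear disk bundle over $E$ has the same torsion as $E$.
\item[(T4)] The circle bundle of a complex line bundle $\xi$ has $\tau_{2k}=s_kc_1(\xi)^{2k}$, where $s_k=(-1)^{k+1}\zeta(2k+1)/(2k)!\ne0$.
\item[(T5)] If the fibers are closed and even dimensional, then $\tau_{2k}(E)$ is a multiple of the transfer of a characteristic class of $T\vv E$, namely the degree $4k$ Chern character of $T\vv E\otimes\CC$.
\end{enumerate}
For $x\in\pi_{4k-1}\Diff(Y)$ let $\tau(x)\in\RR$ be the torsion of the associated bundle over $S^{4k}$. This is additive in $x$. By (T2) it does not change when we extend $x$ by the identity to a larger oriented manifold of the same dimension.

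Let $\gamma$ be the Hopf line bundle over $\CP^\infty$ and $c=c_1(\gamma)$. For an $S^1$-space $Y$ and $m\ge1$, let
\[
Y(m)=S(\gamma^{\otimes m})\times_{S^1}Y\longrightarrow\CP^\infty,
\]
and let $Y_r(m)$ be its restriction to $\CP^r$. Let $\mu_a\subset S^1$ be the group of $a$-th roots of unity and put $G=\mu_6$. The rational representation ring of $G$ has as a basis the permutation representations $\QQ[G/\mu_a]$, $a\mid6$. Define an additive function $\omega_k$ on this ring by $\omega_k(\QQ[G/\mu_a])=a^{2k}$.

\begin{lem}\label{lem:torsion}
Suppose that $G$ acts smoothly on a compact oriented manifold $F$, preserving orientation. Let $\chi_G(F)=\sum(-1)^i[H_i(F;\QQ)]$. Then
\[
\tau_{2k}\big((S^1\times_GF)_r(m)\big)=\omega_k(\chi_G(F))\,s_k(mc)^{2k}.
\]
\end{lem}

\begin{proof}
Choose an equivariant handle decomposition of $F$ \cite{Was}. A handle is an oriented disk bundle over an orbit $G/\mu_a$. It contributes a disk bundle over $(S^1/\mu_a)_r(m)=S(\gamma^{\otimes am})$, so the formula holds for it by (T3) and (T4). The formula holds for the attaching region by induction on dimension. Both sides are additive in the sense of (T2).
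\end{proof}

\subsection{Circle bundles in Euclidean space}\label{ss12}

\begin{prop}\label{prop:embed}
Let $d\ge5$, let $U$ be a representation $G\to SO(d-1)$, and let $J=S^1\times_GD(U)$. For every $r$ there is an $m\ge1$ so that $J_r(m)$ embeds fiberwise in $\CP^r\times\RR^d$.
\end{prop}

Let $\psi_e:\CP^\infty\to\CP^\infty$ raise the homogeneous coordinates to the $e$-th power. It preserves each $\CP^r$ and pulls $Y(m)$ back to $Y(em)$. We use these maps to kill obstructions.

\begin{lem}[extension lemma]\label{lem:extend}
Let $j\ge1$ and let $(C,C')$ be a finite $S^1$-CW pair with finite isotropy groups, whose underlying space has dimension at most $j$. Suppose that we have a fibration over $C_{r+j}(m)$ with a section over $C'_{r+j}(m)$. Suppose that its fibers are simple and $(j-1)$-connected, with $\pi_j$ finite. Then, after pulling back along some $\psi_e$, the section over $C'_r(em)$ extends to $C_r(em)$.
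\end{lem}

\begin{proof}
Let $\pi$ be a local system on $C(m)$ and order the integers $e$ by divisibility. We claim that
\begin{equation}\label{eq:colim}
\varinjlim_e H^i(C(em),C'(em);\pi)=0
\end{equation}
if $i\ge j+2$, and also if $i=j+1$ and $\pi$ is finite. It is enough to consider one cell $S^1/\mu_a\times(D^s,S^{s-1})$, where $s\le j-1$. The space $(S^1/\mu_a)(em)$ is a $K(\ZZ/aem,1)$. The maps of the system are isomorphisms on the circle fibers, so they are onto on $\pi_1$. The limit for this cell is therefore the continuous cohomology $H^{i-s}(\widehat\ZZ;\pi)$. This vanishes in degrees $\ge3$, and in degree $2$ when $\pi$ is finite \cite[I.3]{Serre}. The claim follows.

The inclusion $C_{r+j}(m)\subset C(m)$ is $(2r+2j+1)$-connected, and the same is true for $C'$. So \eqref{eq:colim} also holds over $\CP^{r+j}$ when $i\le2r+j$. Now lift the section through the Moore-Postnikov tower of the fibration. The obstructions lie in $H^i(-;\pi_{i-1})$ for $i\ge j+1$. Each of the finitely many with $i\le 2r+j$ is killed in its turn by a pull-back. The others vanish on $C_r(em)$, which has dimension at most $2r+j$.
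\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:embed}]
Let $S=S^1/G$ be the core circle of $J$. The Taylor tower $T_j=T_j\Emb(S,\RR^d)$ is natural for rotations of $S$ and has the following properties (\cite{W}, \cite{GW}, \cite{GK}; see also \cite{KK2} for the naturality of (3)).
\begin{enumerate}
\item The connectivity of $\Emb(S,\RR^d)\to T_j$ tends to infinity with $j$.
\item $T_1$ is the space of formal immersions, so $T_1\simeq\Map(S,S^{d-1})$.
\item For $j\ge2$ let $C$ be the compactified space of unordered configurations of $j$ points in $S$. A point of $T_{j-1}$ determines, naturally and in families, a fibration over $C$ with a section over $\partial C$. Its lifts to $T_j$ are the extensions of this section. The fiber is the total homotopy fiber of the cube of configuration spaces $\Emb(\alpha,\RR^d)$, $\alpha\subseteq\{1,\dots,j\}$, which is $(j-1)(d-2)$-connected.
\end{enumerate}
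Choose $l$ so that $\Emb(S,\RR^d)\to T_l$ is $(2r+2)$-connected. A constant map $S\to S^{d-1}$ gives a section of $T_1(1)$ over all of $\CP^\infty$. In (3), $C$ is a compact $j$-manifold on which $S^1$ acts with finite isotropy groups, and $(j-1)(d-2)\ge j$. So we can apply Lemma \ref{lem:extend} for $j=2,\dots,l$, starting over a sufficiently large projective space. We get a section of $T_l(m)$ over $\CP^{r+1}$ for some $m$. It lifts to a fiberwise embedding of $S_{r+1}(m)$ in $\CP^{r+1}\times\RR^d$.

We now have two oriented vector bundles over $S_{r+1}(m)$, the normal bundle and $(S^1\times_GU)_{r+1}(m)$. The oriented isometries between their fibers form a bundle with fiber $SO(d-1)$. By Lemma \ref{lem:extend} with $j=1$, the two vector bundles become isomorphic over $S_r(em)$ for some $e$. A fiberwise tubular neighborhood is the required embedding of $J_r(em)$.
\end{proof}

\subsection{Surgery along a circle bundle}\label{ss13}

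From here to the end of Section \ref{sec2}, $d\ge5$ is odd.

\subsubsection{The mapping torus}

Let $z\in G$ act on $\CC^2$ by $(z^3,z^2)$ and let $g$ be a generator of $G$. The join $\Gamma=\mu_2\ast\mu_3\subset S^3$ is an invariant graph. Its vertices form the orbits $G/\mu_3$ and $G/\mu_2$, and its six edges are permuted freely. On
\[
H:=H_1(\Gamma;\ZZ)=\widetilde H_0(\mu_2)\otimes\widetilde H_0(\mu_3)
\]
the generator $g$ has characteristic polynomial $t^2-t+1$. So $1-g$ is invertible on $H$ and on its dual $H^\vee$. Since $[H\otimes\QQ]=1-\chi_G(\Gamma)$, we have
\begin{equation}\label{eq:omega}
\omega_k(H\otimes\QQ)=6^{2k}-3^{2k}-2^{2k}+1=(2^{2k}-1)(3^{2k}-1).
\end{equation}

The suspension of $\Gamma$ is a simply connected $2$-complex in the sphere $S(\CC^2\oplus\RR)\subset S(\CC^2\oplus\RR^{d-3})=S^d$. Let $Z$ be the boundary of a thin smooth invariant regular neighborhood of it in $S^d$. Since the codimension is at least $3$, $Z$ is simply connected. The fixed sphere $S^{d-4}$ is connected and has points on both sides of $Z$. So $Z$ contains a fixed point. Let $D(U)\subset Z$ be a linear disk around this point and let $F$ be the closure of its complement. Then $F$ is simply connected. By the Mayer-Vietoris sequence and Alexander duality, the reduced homology of $F$ is the sum of $H$ in degree $2$ and $H^\vee$ in degree $d-3$. Both degrees are even, so
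\begin{equation}\label{eq:chi}
\chi_G(F)-\chi_G(D(U))=2[H\otimes\QQ].
\end{equation}

The $S^1$-manifolds
\[
J=S^1\times_GD(U),\qquad J'=S^1\times_GF
\]
have the same boundary. Collapsing the complement of a collar in $F$ gives a map $J'\to J$ which is the identity on the boundary. It is an isomorphism on $\pi_1$. It is also an isomorphism on integral homology, by the Wang sequence, because $1-g$ is invertible on $\widetilde H_\ast(F)$.

\subsubsection{The bundles}

For each $r$, use Proposition \ref{prop:embed} to embed some $J_r(m_r)$ in the interior of $\CP^r\times D^d$. Replace it by $J'_r(m_r)$ and call the resulting bundle $\Delta_r\to\CP^r$. Its vertical boundary is $\CP^r\times S^{d-1}$. Its fibers are contractible, by the van Kampen and Mayer-Vietoris theorems. By (T2), Lemma \ref{lem:torsion}, \eqref{eq:omega} and \eqref{eq:chi},
\[
\tau_{2k}(\Delta_r)=a_{k,r}\,c^{2k},\qquad a_{k,r}=2(2^{2k}-1)(3^{2k}-1)s_km_r^{2k}\ne0.
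\]

Bundles with contractible fibers and with boundary identified with $S^{d-1}$ can be added by boundary connected sum $\natural$. Their classifying space is a homotopy associative $H$-space whose $\pi_0$ is the group of homotopy $d$-spheres. So these bundles have inverses.

Let $\epsilon$ generate $H^2(S^2)$ and choose $f:\CP^r\times S^2\to\CP^{r+1}$ with $f^\ast c=c+\epsilon$. Let $\Delta_r^-\to\CP^r$ be an inverse of the restriction of $f^\ast\Delta_{r+1}$ to $\CP^r\times\ast$. Define
\begin{equation}\label{eq:Xi}
\Xi_r=f^\ast\Delta_{r+1}\ \natural\ (\Delta_r^-\times S^2)\longrightarrow\CP^r\times S^2.
\end{equation}
This is trivial over $\CP^r\times\ast$. So it is given by a clutching map
\[
\phi_r:\CP^r_+\wedge S^1\to\Diff(D^d).
\]
Its torsion is
\begin{equation}\label{eq:tauXi}
\tau_{2k}(\Xi_r)=a_{k,r+1}\big((c+\epsilon)^{2k}-c^{2k}\big)=2k\,a_{k,r+1}\,c^{2k-1}\epsilon .
\end{equation}

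\begin{proof}[Proof of Theorem \ref{thmB}]
The rational Hurewicz map of a simply connected suspension is onto. So there is a map
\[
\beta:S^{4k-1}\to\Sigma\CP^{2k-1}\vee S^1\simeq\CP^{2k-1}_+\wedge S^1
\]
of nonzero degree on the top cell. For $r\ge2k-1$ put
\begin{equation}\label{eq:x}
x_r=[\phi_r\circ\beta]\in\pi_{4k-1}\Diff(D^d).
\end{equation}
Then $\tau(x_r)\neq0$ by \eqref{eq:tauXi}.
\end{proof}

\section{Embedding calculus}\label{sec2}

To insert these examples into an arbitrary bundle, we need versions of them on the fibers of a linear disk bundle $D(V)$. In this section categories are $\infty$-categories, and limits and mapping spaces are derived.

\subsection{Review of the Taylor tower}\label{ss21}

Let $Y$ be a compact $d$-manifold and let $T_l(Y)=T_l\Emb_\partial(Y,Y)$, based at the identity. Let $\cD$ be the category whose objects are the manifolds
\[
O_j=\partial Y\times[0,1)\ \sqcup\ \{1,\dots,j\}\times\RR^d,\qquad 0\le j\le l,
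\]
and whose morphisms are the embeddings fixing the boundary. Any $d$-manifold $Y'$ with boundary $\partial Y$ gives a presheaf $\cE_{Y'}=\Emb_\partial(-,Y')$ on $\cD$. The space $\cE_{Y'}(O_j)$ is equivalent to the space of ordered configurations of $j$ framed points in the interior of $Y'$. By \cite[\S9]{BW},
\[
T_l(Y)\simeq\Map(\cE_Y,\cE_Y).
\]

\begin{lem}\label{lem:finite}
For presheaves $\cF$ on $\cD$, the space $\Map(\cE_Y,\cF)$ is an iterated finite limit of values of $\cF$, naturally in $\cF$.
\end{lem}

\begin{proof}
This is the handle induction of \cite{W}. Given $l+1$ disjoint closed subsets of the interior of $Y$, any configuration of at most $l$ points misses one of them. So $\cE_Y$ is the colimit of the presheaves of the manifolds obtained by removing one or more of these subsets. Build $Y$ from a collar of $\partial Y$ by attaching handles. Take the subsets to be parallel cocores of a handle of highest index, and repeat. This reduces us to a collar and finitely many open disks. If there are more than $l$ disks, take the subsets to be disks. We end with representable presheaves.
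\end{proof}

Let $\Phi_l(Y)$ be the homotopy fiber of $\Diff(Y)\to T_l(Y)$. The groups $\pi_i\Diff(Y)$ are countable, and for $i\ge1$ so are the $\pi_iT_l(Y)$ by the lemma. Hence $\pi_i\Phi_l(Y)$ is countable for $i\ge1$. We use two results of Krannich and Kupers.
\begin{enumerate}
\item[(K1)] Extension by the identity makes $\Diff(Y)$, together with the tower $T_l(Y)$ under it, a functor on the category of compact $d$-manifolds and embeddings. This follows from the extension of the Taylor tower to bordism categories in \cite{KK2}, applied to nullbordisms as in \cite{KK1}.
\item[(K2)] The limit $\holim_l\Phi_l(Y)$ is the loop space of the Disc-structure space of $Y$. For $d\ge5$ it takes embeddings which are equivalences on tangential $2$-types to equivalences \cite[Theorem A and \S5]{KK1}. This includes every embedding between simply connected spin manifolds.
\end{enumerate}
We need a form of (K2) at a finite stage.

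\begin{lem}[compression lemma]\label{lem:compress}
Let $\cP$ be a finite poset and let $Y'\to Y$ be a map of $\cP$-diagrams of compact $d$-manifolds and embeddings. Suppose that all of these manifolds are simply connected and admit spin structures. Let $i\ge3$. Then there is an $l$ so that every element of $\pi_i\holim_\cP\Diff(Y)$ which comes from $\holim_\cP\Phi_l(Y)$ also comes from $\holim_\cP\Diff(Y')$.
\end{lem}

\begin{proof}
For $\sigma\in\cP$ let $\Psi_l(\sigma)$ be the fiber of $\Phi_l(Y'_\sigma)\to\Phi_l(Y_\sigma)$. By (K2) and the Milnor sequence, the tower $\{\pi_j\Psi_l(\sigma)\}_l$ has $\lim=\lim^1=0$ for $j\ge2$. A tower of countable abelian groups with $\lim^1=0$ is Mittag-Leffler \cite{Gray}. So these towers are pro-zero.

The group $\pi_{i-1}\holim_\cP\Psi_l$ has a natural finite filtration whose quotients are subquotients of finite products of groups $\pi_j\Psi_l(\sigma)$ with $j\ge i-1$. So these groups also form a pro-zero tower. Choose $l$ so that the map from its $l$-th term to its first term is zero. Then the image of $\pi_i\holim_\cP\Phi_l(Y)$ in $\pi_i\holim_\cP\Phi_1(Y)$ lifts to $\pi_i\holim_\cP\Phi_1(Y')$.
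\end{proof}

\subsection{Localization}\label{ss22}

\begin{thm}\label{thm:invisible}
For all $k,l\ge1$ there is an $x\in\pi_{4k-1}\Diff(D^d)$ with $\tau(x)\ne0$ which lifts to $\pi_{4k-1}\Phi_l(D^d)$.
\end{thm}

We will take $x$ to be a multiple of the element $x_r$ of \eqref{eq:x}, for large $r$. First we replace $T_l(D^d)$ by a construction which allows arbitrary coefficients.

\subsubsection{Rational endomorphisms}

By an \emph{algebra} we mean a commutative differential graded $\QQ$-algebra, possibly unbounded. Let $C^\ast$ be Sullivan's cochain functor. Put $\cE=\cE_{D^d}$ and $\cA=C^\ast\circ\cE$. For an algebra $R$, let $\cG(R)$ be the space of endomorphisms of $\cA\otimes R$ as a $\cD$-diagram of $R$-algebras, based at the identity. Taking cochains gives a map $T_l(D^d)\to\cG(\QQ)$.

\begin{lem}\label{lem:G}\
\begin{enumerate}
\item $\cG(C^\ast(Q))\simeq\Map(Q,\cG(\QQ))$ for any space $Q$.
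\item The kernel of $\pi_iT_l(D^d)\to\pi_i\cG(\QQ)$ is a torsion group for $i\ge2$.
\item There are vector spaces $\Pi^i$, $i\in\ZZ$, which are finite dimensional for $i\ge1$, and a bijection of pointed sets, natural in $R$,
\[
\pi_1\cG(R)\cong\prod_i\Hom(\Pi^i,H^{i-1}(R)).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The space $\cE(O_j)$ is equivalent to the product of $O(d)^j$ and a configuration space of $\RR^d$. So it is equivalent to a finite complex with nilpotent components. Therefore the functor $R\mapsto\cA\otimes R$, from algebras to diagrams of algebras, preserves limits and filtered colimits. It has a left adjoint, so there is an algebra $\cO$ with
\[
\cG(R)\simeq\Map(\cA,\cA\otimes R)\simeq\Map(\cO,R).
\]
This gives (1), since $C^\ast(Q)$ is the limit over $Q$ of the constant diagram $\QQ$.

By \cite{BG}, $\cG(\QQ)\simeq\Map(\cE,\cE_\QQ)$, where $\cE_\QQ$ is the componentwise rationalization. By Lemma \ref{lem:finite}, the fiber of $T_l(D^d)\to\cG(\QQ)$ is an iterated finite limit of fibers of the maps $\cE(O_j)\to\cE(O_j)_\QQ$. So its homotopy groups in degrees $\ge2$ are torsion, which gives (2). The same lemma shows that $\pi_i\cG(\QQ)$ is countable for $i\ge1$.

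The base point of $\cG(R)$ is the composite of an augmentation $\cO\to\QQ$ with the unit of $R$. Let $\Pi^\ast$ be the cohomology of the derived indecomposables of the augmented algebra $\cO$. For $s\ge1$, the algebra $R\otimes C^\ast(S^s)$ is naturally equivalent to the trivial square zero extension $R\oplus R[-s]$. So $\Omega^s\cG(R)$ is the space of derivations $\cO\to R[-s]$, and
\[
\pi_s\cG(R)\cong\prod_i\Hom(\Pi^i,H^{i-s}(R)).
\]
Taking $R=\QQ$, we see that the dual of $\Pi^s$ is countable. So $\Pi^s$ is finite dimensional.
\end{proof}

\subsubsection{Inverting the Euler class}

The class $c$ is nilpotent on each $\CP^r$, so we use all $r$ at once. Let
\[
Q=\coprod_{r\ge1}\CP^r,\qquad R=C^\ast(Q),
\]
and let $c\in H^2(R)$ be the class which is $c$ on every component. Suppose that $Y\to Q$ is a bundle of $d$-manifolds with vertical boundary $Q\times S^{d-1}$. Let $\cA(Y)$ be the diagram of $R$-algebras which sends $O_j$ to the cochains on the total space of the bundle over $Q$ with fibers $\Emb_\partial(O_j,Y_b)$. Thus $\cA(Q\times D^d)\simeq\cA\otimes R$.

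\begin{lem}[localization lemma]\label{lem:local}
Let $P$ be a subbundle of the interior of $Y$ with compact codimension $0$ fibers. Suppose that $c$ pulls back to zero in $H^2(P;\QQ)$. Then $\cA(Y)[c^{-1}]\to\cA(Y-P)[c^{-1}]$ is an equivalence.
\end{lem}

\begin{proof}
Let $C_0$ be the space of fiberwise configurations of $j$ framed points $y_1,\dots,y_j$ in $Y$. Let $C_i\subset C_0$ be the open set where $y_1,\dots,y_i\notin P$. Let $P^+\simeq P$ be an open collar neighborhood of $P$. By excision, $H^\ast(C_{i-1},C_i;\QQ)$ can be computed on the set where $y_i\in P^+$. So the action of $H^\ast(Q;\QQ)$ on it factors through $H^\ast(P^+;\QQ)$, and $c$ acts as zero. Therefore $c^j$ annihilates $H^\ast(C_0,C_j;\QQ)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invisible}]
By Lemma \ref{lem:G}(1), the maps $\phi_r$ together give an element $\delta\in\pi_1\cG(R)$. We first show that $\delta$ becomes trivial in $\pi_1\cG(R[c^{-1}])$.

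Regard the bundles \eqref{eq:Xi} as one family of bundles $\Xi^s\to Q$ parametrized by $s\in S^2$. Then
\begin{equation}\label{eq:family}
s\longmapsto\cA(\Xi^s)[c^{-1}]
\end{equation}
is a family of diagrams of $R[c^{-1}]$-algebras over $S^2$. Its clutching loop is the image of $\delta$, so we have to show that this family is trivial. By construction there are inclusions, varying continuously with $s$,
\[
\Xi^s\ \supset\ \Xi^s_\circ\ \subset\ (Q\times D^d)\,\natural\,\Delta^- .
\]
Here $\Xi^s_\circ$ is the complement of the $J'$-bundle on the left and of the $J$-bundle on the right. Over each $\CP^r$, these two subbundles map to a circle bundle with Euler class $6m_{r+1}c$. So $c$ vanishes rationally on both. By Lemma \ref{lem:local}, both inclusions induce equivalences on $\cA(-)[c^{-1}]$. The bundle on the right does not depend on $s$. Hence \eqref{eq:family} is trivial.

By Lemma \ref{lem:G}(3), $\delta$ is a sequence of linear maps $\Pi^i\to H^{i-1}(Q;\QQ)$. We have shown that each of their values is annihilated by a power of $c$. Since $\Pi^1,\dots,\Pi^{4k-1}$ are finite dimensional, one power $c^e$ annihilates all values on these spaces. Take $r\ge2k-1+e$. Then multiplication by $c^e$ is injective on $H^\ast(\CP^r;\QQ)$ in degrees $\le4k-2$. So all values of $\delta$ restrict to zero on $\CP^{2k-1}\subset\CP^r\subset Q$. By Lemma \ref{lem:G}(1) and (3), the composite
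\[
\CP^{2k-1}_+\wedge S^1\xrightarrow{\ \phi_r\ }\Diff(D^d)\to T_l(D^d)\to\cG(\QQ)
\]
is null homotopic. By Lemma \ref{lem:G}(2), the image of $x_r$ in $\pi_{4k-1}T_l(D^d)$ has finite order. So a nonzero multiple of $x_r$ lifts to $\Phi_l(D^d)$.
\end{proof}

\subsection{Changing the tangent bundle}\label{ss23}

Let $V$ be a spin vector bundle of rank $d$ over a compact manifold $A$. We connect $D(V)$ to the trivial disk bundle by a family of simply connected spin manifolds whose topology is allowed to jump.

\begin{lem}\label{lem:bridge}
There are a triangulation of $A$ and smooth bundles $Y_\sigma\to\sigma$ over its simplices, whose fibers are compact simply connected spin $d$-manifolds, with compatible fiberwise inclusions
\[
D(V|\sigma)\sqcup(\sigma\times D^d)\subset Y_\sigma,\qquad Y_\sigma|\rho\subset Y_\rho\quad\text{for }\rho\subset\sigma.
\]
\end{lem}

\begin{proof}
We twice use the following procedure for choosing disjoint families of points or circles in fibers of dimension $d-1\ge4$. Cover the base by finitely many compact sets, each inside an open set over which the bundle is trivialized, and treat them one at a time. Over each point $a$ of the current set, choose a point or circle in the fiber which misses the finitely many compact families chosen earlier. Extend it so that it is constant in the trivialization. It still misses the earlier families over a compact contractible neighborhood of $a$. Keep finitely many of these neighborhoods, whose interiors cover the current set. Finally, perturb the new constant points or circles so that they are disjoint from each other.

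First apply this to points of the sphere bundle $S(V)$. We get disjoint sections over compact contractible sets $A_i^+$ whose interiors cover $A$. Choose distinct points $w_i\in S^{d-1}$. Over $A_i^+$, attach to $D(V)\sqcup(A\times D^d)$ a thin oriented $1$-handle $h_i$ joining the $i$-th section to $w_i$. Extend the spin structure over $h_i$. Choose compact sets $A_i$ in the interior of $A_i^+$ whose interiors still cover $A$.

Every point of $A$ has a neighborhood which is contained in $A_i^+$ whenever it meets $A_i$. If the neighborhood is small, we can trivialize over it the two disk bundles together with these handles $h_i$. Use these trivializations in the procedure, over $A_i\cap A_j$ for each pair $i<j$ in turn. This time choose circles in the boundary which run once over $h_i$, once over $h_j$, and miss $h_s|A_s$ for $s\ne i,j$. We get disjoint families of circles over compact contractible sets $A_{ij\alpha}$ whose interiors cover $A_i\cap A_j$. Attach a thin $2$-handle $h_{ij\alpha}$ along each family, with the framing for which the spin structure extends.

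Triangulate $A$ so finely that every simplex lies in some $A_i$, and every simplex in $A_i\cap A_j$ lies in some $A_{ij\alpha}$. Let $Y_\sigma$ be the union over $\sigma$ of the two disk bundles, the $h_i$ with $\sigma\subset A_i$, and the $h_{ij\alpha}$ with $\sigma\subset A_i\cap A_j\cap A_{ij\alpha}$. The fibers are spin. They are connected because some $h_i$ is present. They are simply connected because the loop through any two $1$-handles which are present is killed by a $2$-handle. Passing to a face only adds handles.
\end{proof}

If $E\to L$ is a linear disk bundle, a \emph{bundle of $h$-cobordisms on $E$} will mean a smooth bundle $K\to L$ containing $E\times0\cup\partial\vv E\times I$ in its vertical boundary, whose fibers are diffeomorphic to those of $E\times I$ relative to this subset. The rest of the vertical boundary is a disk bundle $\tp(K)$.

\begin{prop}\label{prop:twisted}
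For each $k\ge1$ there is a bundle $K\to A\times D^{4k}$ of $h$-cobordisms on $D(V)\times D^{4k}$, trivialized near $A\times S^{4k-1}$, and a real number $t\ne0$, with the following property. Over each $a\times(D^{4k},S^{4k-1})$, the torsion of $K$ is $t$ and the torsion of $\tp(K)$ is $2t$.
\end{prop}

\begin{proof}
Let $\Ann(V)=\{v\in V:1\le|v|\le2\}$. Apply Lemma \ref{lem:bridge} to the disk bundle of radius $2$, and let $\cP$ be the poset of simplices under reverse inclusion. Since simplices are contractible, we get maps of $\cP$-diagrams of simply connected spin manifolds
\[
\Ann(V)\longrightarrow Y\longleftarrow D^d,
\]
where the last diagram is constant. The space $\holim_\cP\Diff(\Ann(V))$ is equivalent to the group of fiberwise diffeomorphisms of $\Ann(V)$ over $A$ which fix the vertical boundary.

Let $l$ be given by Lemma \ref{lem:compress} for $\Ann(V)\to Y$ and $i=4k-1$. Let $x$ be given by Theorem \ref{thm:invisible} for this $l$, and put $t=\tau(x)$. The constant family $x$ gives an element of $\pi_{4k-1}\holim_\cP\Diff(Y)$ which comes from $\holim_\cP\Phi_l(Y)$. So it is the image of some $y\in\pi_{4k-1}\holim_\cP\Diff(\Ann(V))$. For $a\in\sigma$, the restriction $y_a$ of $y$ has the same image as $x$ in the diffeomorphism group of the fiber of $Y_\sigma$ over $a$. Hence $\tau(y_a)=t$.

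Use $y$ as a clutching map and fill in the unit disks. We get a disk bundle $\Delta\to A\times D^{4k}$ which contains $D(V)\times D^{4k}$ and is standard near $A\times S^{4k-1}$. Let $K=\Delta\times I$, considered as a bundle of $h$-cobordisms on the unit disks in $\Delta\times0$. Its top is the union of a copy of $\Delta$ and a second copy of the annulus bundle defined by $y$. The torsions are $t$ and $2t$ by (T2) and (T3).
\end{proof}

\section{Smoothing theory}\label{sec3}

\subsection{Review of the smooth structure class}\label{ss31}

We use the following facts from \cite{GIW}. Poincar\'e duality is denoted by $\PD$.
\begin{enumerate}
\item[(S1)] A topologically trivial $h$-cobordism on $N$ is a tangential smoothing of $N\times I$. Its tangential data are determined up to homotopy by being standard near $N\times0$ (Lemma 1.3.3 and \S1.3.3). For large $j$, the product of any tangential smoothing of $N$ with $D^{j+1}$ is equivalent to a topologically trivial $h$-cobordism on $N\times D^j$ (Theorem 1.5.9).
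\item[(S2)] $\Theta$ is additive for $h$-cobordisms with disjoint supports (Proposition 1.5.10).
\item[(S3)] $\Theta$ commutes with stratified embeddings (Corollary 2.4.3). By its construction (Theorem 1.5.14 and \S2.3) it also commutes with restriction to a codimension $0$ submanifold of the base.
\item[(S4)] For a smoothing $K$ of a linear disk bundle, $\Theta(K)=\PD\tau(K)$ (Proposition 2.2.4).
\end{enumerate}

Until the proof of Theorem \ref{thmA} we assume that $\partial_1B$ is empty. A \emph{stratified embedding} of a linear disk bundle $E\to L$ in a bundle $N\to B$ is then a codimension $0$ embedding $\tilde\lambda:E\to N$ covering a codimension $0$ immersion $\lambda$ of $L$ into the interior of $B$, with $\lambda|\partial L$ self-transverse. We orient $L$ by $\lambda$ and identify $H_\ast(E)$ with $H_\ast(L)$.

\subsection{Gluing formulas}\label{ss32}

Let $K$ be a bundle of $h$-cobordisms on $E\to L$ which is trivialized near $\partial L$. By the Alexander trick it is topologically trivial, uniquely up to contractible choice. Its torsion lies in $H^\ast(L,\partial L;\RR)$.

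Suppose that $N'$ is a tangential smoothing of $N$ and $\tilde\lambda:E\to\partial\vv N'$ is a stratified embedding. Attach an external collar to $\partial\vv N'$ and replace $E\times I$ in it by $K$. We get a new tangential smoothing of $N$, which we denote by $N'\cup K$.

\begin{lem}\label{lem:glue}
$\Theta(N'\cup K)=\Theta(N')+\tilde\lambda_\ast\PD\tau(K)$.
\end{lem}

\begin{proof}
Multiplying $N'$, $E$ and $K$ by $D^{j+1}$ changes none of the three terms. For large $j$, (S1) identifies $N'\times D^{j+1}$ with the union of $N\times D^{j+1}$ and a topologically trivial $h$-cobordism $W$ attached along $N\times D_1$, where $D_1\subset S^j$ is a disk. Choose a disk $D_2\subset S^j$ disjoint from $D_1$, and a disk $D_3$ containing both.

The inclusion of $N\times D_2$ in $\partial\vv(N'\times D^{j+1})$ is $(j-1)$-connected on fibers. So, for large $j$, the zero section of $E\times D^{j+1}$ can be moved into $N\times D_2$ by a homotopy covering $\lambda$. By general position this homotopy is an isotopy. After shrinking the disks, it carries all of $E\times D^{j+1}$ along.

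We now have an $h$-cobordism on $N\times D_3$ which is the sum of two with disjoint supports. One is $W$, with class $\Theta(N')$. The other has class $\tilde\lambda_\ast\PD\tau(K)$ by (S3) and (S4). Apply (S2).
\end{proof}

Next suppose that $\tilde\lambda$ is a stratified embedding of $E$ in the interior of $N$. Let $N^K$ be the bundle obtained from $N$ by replacing $E$ with $\tp(K)$. It is fiberwise homeomorphic to $N$ by the Alexander trick.

\begin{cor}\label{cor:interior}
With this homeomorphism, $N^K\times I$ is a tangential smoothing of $N\times I$ which is standard outside $E\times I$, and
\[
\Theta(N^K\times I)=\tilde\lambda_\ast\PD\tau(\tp(K)).
\]
\end{cor}

\begin{proof}
Each fiber of $K$ is a collar on its top and sides. Since the space of collars is contractible, $K$ embeds fiberwise in $\tp(K)\times I$ so that the top goes to $\tp(K)\times1$ and the sides go to $\partial\vv E\times[\frac12,1]$ in the standard way. The closure of the complement is a second bundle $K_-$ of $h$-cobordisms on $E$. By (T2) and (T3), $\tau(K)+\tau(K_-)=\tau(\tp(K))$.

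So $N^K\times I$ is obtained from $N\times I$ by attaching $K$ at one end and $K_-$ at the other, and we can apply Lemma \ref{lem:glue} twice. The resulting homeomorphism to $N\times I$ is isotopic to the given one, because the group of homeomorphisms of $D^d\times I$ fixing $S^{d-1}\times I$ is contractible.
\end{proof}

\subsection{Existence of stratified embeddings}\label{ss33}

Suppose that $N\to B$ has oriented fibers of odd dimension $d\ge5$, and let $V=T\vv N$.

\begin{defn}
A class $u\in H_{q-4k}(N;\QQ)$ is \emph{representable} if it is the fundamental class of a closed submanifold $\Sigma$ of the interior of $N$ so that $V|\Sigma$ is spin and the oriented normal bundle of $\Sigma$ is isomorphic to $V|\Sigma\oplus\RR^{4k}$.
\end{defn}

\begin{lem}\label{lem:PT}
Every class in $H_{q-4k}(N;\QQ)$ has a nonzero representable multiple. Representability is preserved by oriented fiberwise homeomorphisms which are covered by oriented isomorphisms of vertical tangent bundles.
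\end{lem}

\begin{proof}
Let $\widehat N\to N$ be the pull-back of $BSpin(d)\to BSO(d)$. Its fibers $\widehat N_y\simeq\RR P^\infty$ are rationally acyclic. Let $\mathcal T\to N$ be the bundle with fibers
\[
\mathcal T_y=(\widehat N_y)_+\wedge S^{V_y\oplus\RR^{4k}}.
\]
By the Pontryagin-Thom construction, $u$ is representable if and only if its dual in $H^{d+4k}(N,\partial N;\QQ)$ is the pull-back of the Thom class along a section of $\mathcal T$ which is trivial on $\partial N$. This proves the second statement.

The fiber $\mathcal T_y$ is a simply connected suspension with the rational homology of $S^{d+4k}$. Form the fiberwise telescope of the maps of degree $1,2,3,\dots$ in the last suspension coordinate. Its fibers are rational $(d+4k)$-spheres. Since $d+4k$ is odd, the Thom class identifies the telescope with $N\times K(\QQ,d+4k)$. So the dual of any $u$ is given by a section of the telescope. By compactness this section lies in a finite stage. It gives a section of $\mathcal T$ which represents a nonzero multiple of $u$.
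\end{proof}

\begin{lem}\label{lem:directed}
Suppose that $\Sigma$ represents $u$. Let $L=\Sigma\times D^{4k}$ and $E=D(V|\Sigma)\times D^{4k}$. Then there is a stratified embedding $\tilde\lambda$ of $E$ in the interior of $N$ so that $\lambda$ preserves orientation and $\tilde\lambda_\ast[\Sigma]=u$.
\end{lem}

\begin{proof}
The open $q$-manifold $\Sigma\times\RR^{4k}$ embeds in $N$ with normal bundle $V$. So there are two monomorphisms $V|\Sigma\to TN|\Sigma$, the normal one and the vertical one. They are homotopic through monomorphisms, because the Stiefel manifold of $d$-frames in $\RR^{d+q}$ is $(q-1)$-connected and $\dim\Sigma<q$. Taking orthogonal complements, we get a homotopy from the tangent planes of $\Sigma\times\RR^{4k}$ to planes which are transverse to the fibers of $N$.

Gromov's directed embedding theorem \cite[\S\S4.4, 4.5]{EM} says that, if the tangent planes of an embedded open manifold can be rotated into an open subset of the Grassmann bundle, then the embedding is isotopic to one whose tangent planes lie in that subset. So we may assume that $\Sigma\times\RR^{4k}$ is transverse to the fibers. Its projection $\lambda$ to $B$ is then an immersion.

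Restrict to $L$ and perturb so that $\lambda|\partial L$ is self-transverse. Reflect $D^{4k}$ on those components where $\lambda$ reverses orientation. A small vertical tubular neighborhood of $L$ gives $\tilde\lambda$.
\end{proof}

To repeat a construction on the top of an $h$-cobordism we need one more observation.

\begin{lem}\label{lem:top}
Let $M'$ be the top of a topologically trivial $h$-cobordism $W$ on $M$. Then the homeomorphism $M\to M'$ is covered by an oriented isomorphism $T\vv M\cong T\vv M'$.
\end{lem}

\begin{proof}
The sphere bundle of $T\vv W$ is fiber homotopy equivalent to the vertical tangent Euclidean bundle with its zero section removed. The $I$ direction in $W\cong M\times I$ gives a section of the latter. This section points into the inner half space along $M$ and into the outer half space along $M'$. Since half spaces are contractible, $T\vv W$ has a nowhere zero section which is the inward normal along $M$ and the outward normal along $M'$. Its orthogonal complement is a vector bundle on $M\times I$ which restricts to $T\vv M$ and $T\vv M'$ at the ends.
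\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{ss34}

\subsubsection{Realization}

First we reduce to the case $\partial_1B=\emptyset$. Let $M^{(2)}\to B^{(2)}$ be the double of $M\to B$ along $\partial_1B$. Each half is a retract of the double, so restriction $H_\ast(M^{(2)})\to H_\ast(M,M_{\partial_1B})$ is onto. By (S3), restricting $h$-cobordisms from $M^{(2)}$ to $M$ takes a spanning subgroup of realized classes to a spanning subgroup of realized classes. A spanning subgroup of the lattice $\Lambda_M$ has finite index. So we may assume that $\partial_1B$ is empty, and it is enough to realize all integer combinations of the elements of one basis.

Let $N=M$ if $n$ is odd and $N=M\times I$ if $n$ is even. The fiber dimension $d$ of $N$ is odd and at least $5$. Let $V=T\vv N$. Choose a compact manifold $A$ with a $(q+1)$-connected map to $BSpin(d)$, and let $K_k\to A\times D^{4k}$ be given by Proposition \ref{prop:twisted} for the induced vector bundle. Write
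\[
\tau(K_k)=t_k\times\iota,\qquad\tau(\tp(K_k))=t'_k\times\iota,
\]
where $\iota$ generates $H^{4k}(D^{4k},S^{4k-1})$. In degrees $\le q$ the classes $t_k,t_k'\in H^\ast(A;\RR)$ are polynomials in the Pontryagin classes with nonzero constant terms. Pulling $K_k$ back along a reflection of $D^{4k}$ changes the sign of both.

By Lemma \ref{lem:PT}, $\bigoplus_{k>0}H_{q-4k}(N;\RR)$ has a basis of representable classes $u_i\in H_{q-4k_i}(N;\QQ)$. Put
\[
\theta_i=t_{k_i}(V)\cap u_i,\qquad\theta'_i=t'_{k_i}(V)\cap u_i .
\]
Each of these is a nonzero multiple of $u_i$ plus terms of lower degree. So $\{\theta_i\}$ and $\{\theta_i'\}$ are bases. Suppose that $\Sigma$ represents $u_i$, and let $\tilde\lambda$ be given by Lemma \ref{lem:directed}. Let $K$ be the pull-back of $K_{k_i}$ along a map $\Sigma\to A$ classifying the spin bundle $V|\Sigma$. Then
\begin{equation}\label{eq:classes}
\tilde\lambda_\ast\PD\tau(K)=\theta_i,\qquad\tilde\lambda_\ast\PD\tau(\tp(K))=\theta'_i .
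\end{equation}

\emph{The case of odd $n$.} Let $W$ be a topologically trivial $h$-cobordism on $M$ with top $M'$. By Lemmas \ref{lem:top} and \ref{lem:PT}, the classes $u_i$ are representable in $M'$, and $T\vv M'$ has the same Pontryagin classes as $V$. So \eqref{eq:classes} holds for a stratified embedding in $M'$. Attaching $K$ or its reflection to $M'$ gives a new topologically trivial $h$-cobordism on $M$. By Lemma \ref{lem:glue} and (S1), its class is $\Theta(W)\pm\theta_i$. Starting with $M\times I$, we reach every integer combination of the $\theta_i$.

\emph{The case of even $n$.} Write a given integer combination of the $\theta_i'$ as a sum of terms $\pm\theta'_i$. Choose the stratified embeddings for these terms in disjoint slabs $M\times(a,b)\subset N$, and let $K$ be the disjoint union of the corresponding bundles. Then $W=N^K$ is a smoothing of $M\times I$ which is standard near the entire boundary. In particular it is a topologically trivial $h$-cobordism on $M$. By (S1), the tangential data which this gives on $W\times I$ agree with those of Corollary \ref{cor:interior}, since both are standard near $M\times0\times I$. By that corollary and \eqref{eq:classes}, $\Theta(W)$ is the given combination.

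\subsubsection{Low dimensions}\label{low}

Let $n\le3$ and let $W$ be a topologically trivial $h$-cobordism on $S^{4k}\times D^n\to S^{4k}$. Here $\Lambda_M$ has rank one. By (S4), it is enough to show that $\tau(W)=0$. After multiplying by a disk we may assume that $n=3$.

The top of $W$ is a $D^3$-bundle with trivialized boundary. So $\partial\vv W$ is trivial by Hatcher's theorem \cite{H}. The bundle $T\vv W$ is trivial since $W$ retracts to $M$. So the fiberwise double $DW$ has stably trivial vertical tangent bundle, and $\tau(DW)=0$ by (T5). By (T2),
\[
2\tau(W)=\tau(DW)+\tau(\partial\vv W)=0 .
\]
This completes the proof of Theorem \ref{thmA}.\qed

\begin{proof}[Proof of Corollary \ref{corC}]
The rational homotopy of $\cH(\ast)$ is one dimensional in each degree $4k>0$ and zero otherwise, and $\tau$ detects it \cite[Corollary 1.5.3]{GIW}. Since $\Diff(D^5)\subset C(D^4)$, Theorem \ref{thmB} gives surjectivity for $n=4$, and hence for all $n\ge4$. For $n\le3$ the map is zero by \S\ref{low}.
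\end{proof}

\begin{rem}
When $n\ge5$ is odd, Corollary \ref{cor:interior} also applies with $N=M$. It gives bundles $M^K$, fiberwise homeomorphic to $M$, so that the classes $\Theta(M^K\times I)=\theta'_i$ form a basis. This is the form in which smooth structure classes are realized in \cite{GI}, with the condition $n\ge2q+3$ replaced by $n\ge5$.
\end{rem}

\end{document}
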